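\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\DeclareMathOperator{\saw}{saw}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Hereditarily equivalent continua]{Hereditarily equivalent continua cannot be classified by countable structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The arc and the pseudo-arc are homeomorphic to all of their non-degenerate subcontinua. We show that $\R^3$ contains continuum many continua with this property, none a continuous image of another, and that such continua cannot be classified up to homeomorphism by countable structures.
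\end{abstract}

\maketitle

\section{Introduction}

Throughout, a \emph{continuum} is a non-empty compact connected metric space, a \emph{curve} is a one-dimensional continuum, and maps between continua are continuous. We write $I=[0,1]$, $\N=\{0,1,\dots\}$, and $d_H$ for the Hausdorff distance. Finite products carry the maximum metric. A continuum is \emph{hereditarily indecomposable} if any two of its subcontinua which meet are nested, and \emph{tree-like} if it is an inverse limit of trees.

A non-degenerate continuum is \emph{hereditarily equivalent} when all of its non-degenerate subcontinua are homeomorphic to one another. In 1921 Mazurkiewicz \cite{Maz} asked whether this property singles out the arc. Moise \cite{Moi} found a second example, the pseudo-arc, which was then characterized by Bing \cite{Bing}. Any further example must be hereditarily indecomposable, by a theorem of Henderson \cite{Hen}. It must also be tree-like, by a theorem of Cook \cite{Cook}, and so it embeds in $\R^3$. Hoehn and Oversteegen \cite{HO} proved that the plane contains no further example. They left open whether $\R^3$ contains one, and with it the problem of listing all hereditarily equivalent continua.

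We show that there are continuum many, and that no reasonable list of them exists.

\begin{thm}\label{thm:many}
There is a family of continuum many hereditarily equivalent continua in $\R^3$, none of which is a continuous image of another. No continuum can be mapped onto uncountably many members of this family.
\end{thm}

\begin{thm}\label{thm:main}
Let $\mathcal H$ be the space of hereditarily equivalent subcontinua of the Hilbert cube, with the Hausdorff metric.
\begin{enumerate}
\item There is no Borel assignment of countable structures (in a countable language) to the members of $\mathcal H$ under which two continua are homeomorphic exactly when their structures are isomorphic.
\item There is a Borel map $(\{0,1\}^\N)^\N\to\mathcal H$ under which two sequences have homeomorphic images exactly when they enumerate the same set.
\end{enumerate}
\end{thm}

Thus neither real numbers, nor countable groups, nor countable graphs can serve as complete invariants.

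To each sequence $\bs=(s^0,s^1,\dots)$ of points of $I^\N$ we attach a continuum $X_\bs$. It is hereditarily equivalent, and up to homeomorphism it depends only on the set of cosets $s^i+c_0$, where $c_0$ is the space of null sequences (Theorem \ref{thm:homeo}). Yet any one continuum maps onto very few of the $X_\bs$ (Corollary \ref{cor:small}). Both facts come from a rule which computes a value at the root of a binary tree from values further out. A single distant node has almost no effect on the root, and this lets us build homeomorphisms. A discrepancy at all nodes of one distant generation reaches the root undiminished, and this tells the continua apart.

The rule was suggested by the hierarchical ``black noises'' of Tsirelson and Vershik \cite{TV}. Our main tool for constructing maps is the lifting theorem of Hoehn and Oversteegen (Theorem \ref{thm:HO} below). The use of continuous decompositions is in the spirit of Bing and Jones \cite{BJ} and Lewis \cite{Lew}, and the final back-and-forth argument is of the kind introduced by Mioduszewski \cite{Mio}. Uncountable families of mutually incomparable continua go back to Waraszkiewicz \cite{War}. We do not decide whether the continua $X_\bs$ are homogeneous.

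\section{Frames}

Let $S\subset I^3$ be the boundary of the square $I^2\times\{0\}$ together with the vertical segment $\{(0,0)\}\times I$, with the maximum norm. Let $\xi_1,\dots,\xi_6$ be the three coordinate functions and their differences from $1$, so that $\|x-y\|=\max_a(\xi_a(x)-\xi_a(y))$. For $x,x'\in S$ and $\sigma\in I$, let $\rho_1,\dots,\rho_{39}$ be the $36$ numbers $\frac12(\xi_a(x)+\xi_b(x'))$, followed by $\sigma$, $1-\sigma$ and $1$. Let
\[F_\sigma(x,x',\cdot)\colon I\to S\]
be the path which starts at the origin and, for $i=1,\dots,39$ in turn, climbs the segment to height $\rho_i$, comes back down, and runs once around the square in a fixed direction. Each of these $117$ moves is made at constant speed in time $1/117$.

\begin{lem}\label{lem:rule}
\begin{enumerate}
\item[(a)] There is a subset of $I$ on which $F_\sigma(x,x',\cdot)$ is onto $S$ and does not depend on $\sigma,x,x'$.
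\item[(b)] $\|F_\sigma(x,x',p)-F_\tau(y,y',p)\|\le\max\{|\sigma-\tau|,\ \frac12(\|x-y\|+\|x'-y'\|)\}$.
\item[(c)] Let $\delta\le\frac14$, let $Z$ be a continuum, and let $p,q\colon Z\to I$ be maps with $p$ onto. If $\|F_\sigma(x,x',p(z))-F_\tau(y,y',q(z))\|<\delta$ for all $z\in Z$, then the maximum in \textup{(b)} is less than $\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (a) and (b) are immediate. For (c), let $\vartheta(p)\in[0,156]$ be the distance travelled along the square up to time $p$. Then $\vartheta\circ p-\vartheta\circ q$ stays within $\frac12$ of $4\mathbb Z$, hence of a single multiple of $4$. That multiple is $0$, because $\vartheta\circ p$ takes both values $0$ and $156$. So when the first path is at the top of its $i$-th climb, the height of the second is at most its own $i$-th number $\rho_i'$. Hence $\rho_i-\rho_i'<\delta$ for every $i$, which is the assertion.
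\end{proof}

For $s\in I^\N$ and $d\in\N$, the \emph{piece} $N_d(s)$ is the compact set of all families $(x_w,a_w,p_w)$ in $S\times I\times I$, indexed by the finite binary words $w$, such that
\[x_w=F_{s_{d+|w|}}(x_{w0},x_{w1},p_w)\quad\text{for all }w.\]
We metrize it by the supremum of the coordinate distances, weighted by $2^{-|w|}$. The \emph{value} of a point is $x_\emptyset$. Listing the subtree at $0$, then $a_\emptyset$, then the subtree at $1$, then $p_\emptyset$, we obtain the \emph{splitting}
\[N_d(s)=N_{d+1}(s)\times I\times N_{d+1}(s)\times I.\]
By Lemma \ref{lem:rule}(b), moving the first or third coordinate a distance $\Delta$ moves the point by at most $\Delta/2$.

\begin{lem}\label{lem:convert}
Whenever $s-t\in c_0$ there are homeomorphisms $N_d(s)\to N_d(t)$ which preserve all $a_w$ and $p_w$, and which are compatible with splitting and with composition.
\end{lem}

\begin{proof}
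Given a point $(x_w,a_w,p_w)$ of $N_d(s)$, we claim there is exactly one point $(y_w,a_w,p_w)$ of $N_d(t)$ with $\max_{|w|=n}\|x_w-y_w\|\to0$. Uniqueness follows from Lemma \ref{lem:rule}(b). For existence, put $y^n_w=x_w$ when $|w|=n$, and compute $y^n_w$ for $|w|<n$ by the rule for $t$. Let $\e_n=\sup_{k\ge d+n}|s_k-t_k|$. Lemma \ref{lem:rule}(b) gives first $\|y^m_w-x_w\|\le\e_{|w|}$, and then $\|y^m_w-y^n_w\|\le\e_n$ for $|w|\le n\le m$. So $y^n_w$ converges, uniformly in the given point, to a suitable $y_w$. The remaining assertions follow from uniqueness.
\end{proof}

From now on we identify pieces by these homeomorphisms. Where values or distances are needed, we use any one fixed representative.

A \emph{frame} is a finite product $L=L_1\times\dots\times L_T$ whose factors, called \emph{steps}, are pieces or copies of $I$. The latter are called \emph{dials}. Splitting all pieces $n$ times gives the \emph{refinement of depth $n$}, which is the same space. Unless a refinement is specified, a piece or dial of $L$ means one belonging to any refinement. Altering one piece of the refinement of depth $n$ moves a point by at most $2^{-n}$. The \emph{data} of a point in this refinement are its dial coordinates and the values of its pieces. They determine the point to within $2^{-n}$.

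We think of $L_\ell$ as occupying the time interval $[\ell-1,\ell]$, and of the four factors of a piece as occupying the four quarters of its interval. The endpoints of all these intervals are called \emph{cuts}. A cut $c$ gives a factorization $L=L_{<c}\times L_{>c}$, and \emph{fibers}
\[L(z,c)=\{z'\in L: z'_{<c}=z_{<c}\}.\]
For a piece or dial $j$ we write $z_j$ for the coordinate of $z$ in $j$, and $z_{<j}$ for the part of $z$ before $j$.

\begin{lem}\label{lem:mix}
Let $z^1,\dots,z^r\in L$ and $0=t_0\le\dots\le t_r=T$. There is a unique point of $L$, their \emph{mixture}, such that
\begin{itemize}
\item it agrees with $z^k$ on each piece whose time interval lies in $[t_{k-1},t_k]$;
\item on each dial $j$ it is the average of the numbers $z^k_j$, weighted by the length of the overlap of $[t_{k-1},t_k]$ with the time interval of $j$.
\end{itemize}
The mixture depends continuously on the $z^k$ and $t_k$.
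\end{lem}

\begin{proof}
At depth $n$ the conditions leave at most $r$ pieces unspecified. They therefore define decreasing non-empty compact sets of diameter at most $r2^{-n}$. A limit of mixtures satisfies the limiting conditions except possibly on pieces whose closed time interval contains some $t_k$. There are boundedly many of these at each depth, so the limit is the limiting mixture.
\end{proof}

We write $[z,z']_t$ for the mixture which follows $z$ until time $t$ and $z'$ afterwards. Letting $t$ vary shows that frames are contractible.

\begin{defn}
A map $f$ from a continuum to a frame is \emph{full} on a subcontinuum $C$ if $f_j(C)=I$ for every dial $j$. It is \emph{ordered} if $f_j(C)=I$ whenever $j$ is a dial and $C$ is a subcontinuum on which $f_{<j}$ is not constant.
\end{defn}

\begin{lem}\label{lem:far}
Let $f\colon Z\to N_d(s)$ and $f'\colon Z\to N_d(t)$ be ordered maps of a continuum, at least one of which is full on $Z$. For each $k\ge d$ there is $z\in Z$ at which the values of $f$ and $f'$, taken in $N_d(s)$ and $N_d(t)$ respectively, are at distance at least $\delta=\min\{\frac14,|s_k-t_k|\}$.
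\end{lem}

\begin{proof}
We use induction on $k-d$, and work through the four factors of the splitting. Let $\ell\le3$. Suppose $Z_\ell\subset Z$ is a continuum on which both maps are constant in the factors before the $\ell$-th, while one of them is full in the remaining factors. We start with $Z_1=Z$.

Choose $z\in Z_\ell$. If $d<k$ and the $\ell$-th factor is a piece, use the inductive hypothesis to choose $z$ so that the two values in this factor are at distance at least $\delta$. Let $Z_{\ell+1}$ be the component of $z$ in the subset of $Z_\ell$ where both $\ell$-th coordinates are the same as at $z$. It is a proper subcontinuum of $Z_\ell$, so it is the intersection of a decreasing sequence of strictly larger subcontinua of $Z_\ell$. On each of these, one of the two maps is non-constant in the $\ell$-th factor, and hence full in the later factors. Passing to a subsequence and to the limit, one of the maps is full in the later factors on $Z_{\ell+1}$.

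On $Z_4$ only the last dials vary, and one of them is onto $I$. Lemma \ref{lem:rule}(c) now gives the required point, both when $d=k$ and when $d<k$.
\end{proof}

For a continuum $Y$, let $\Sigma(Y)$ be the set of $s\in I^\N$ for which there is an ordered map $Y\to N_0(s)$ that is full on $Y$.

\begin{cor}\label{cor:small}
$\Sigma(Y)$ is covered by countably many sets $\prod_k J_k$, where each $J_k$ is a closed interval of length at most $\frac14$. In particular $\Sigma(Y)\cap\{0,1\}^\N$ is countable.
\end{cor}

\begin{proof}
For each $s\in\Sigma(Y)$ choose such a map, and let $v_s\colon Y\to S$ be its value. The separable space of maps $Y\to S$ is a countable union of sets of diameter less than $\frac14$. If $v_s$ and $v_t$ lie in the same set, then $|s_k-t_k|<\frac14$ for all $k$, by Lemma \ref{lem:far}.
\end{proof}

\section{The continua}\label{sec:continua}

Fix $\bs=(s^0,s^1,\dots)\in(I^\N)^\N$. We define $X=X_\bs$ as the inverse limit of frames $L^0\leftarrow L^1\leftarrow\cdots$, in each of which every piece is immediately followed by a dial. Let $\pi_n\colon X\to L^n$ be the projections. We use the metric $\max_k2^{-k}\dist(\pi_kx,\pi_kx')$ on $X$, and write $d_n$ for the metric on $L^n$ given by the terms with $k\le n$. Put $\saw(v)=\dist(v,2\mathbb Z)$. For $y$ in $I$ or in $S$, let $e(y)$ be the sum of the coordinates of $y$. The function $e$ is not constant on any non-degenerate subcontinuum.

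Let $L^0=N_0(s^0)\times I$. Given $L^n$, proceed as follows.
\begin{enumerate}
\item Choose a refinement of $L^n$ of depth greater than $n$, and $0<\delta_n<1$, such that points whose data differ by at most $\delta_n$ are within $2^{-n}$ in $d_n$. Call the data $y_1,\dots,y_r$. Let $p_\ell$ be the $\ell$-th step of this refinement if it is a dial, and the dial $p_\emptyset$ of that step if it is a piece.
\item Choose $M$ so that $Me$ varies by at least $4$ on each subcontinuum of $I$ or $S$ of diameter at least $\delta_n$. Define $W\colon L^n\to L^n$ by replacing $p_\ell$ with
\[\saw\bigl(Me(y_{\ell-1})+2p_\ell\bigr)\]
for $\ell=2,\dots,r$ in turn, where $y_{\ell-1}$ is computed after the earlier replacements. The other three factors in the splitting of each piece are left unchanged.
\item Choose a deeper refinement, such that altering any one of its pieces moves the image under $W$ by less than $2^{-n}$ in $d_n$.
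\item Form $L^{n+1}$ by substituting for each dial of this refinement the frame
\[\bigl(I\times N_0(s^0)\times I\times N_0(s^1)\times\dots\times I\times N_0(s^n)\bigr)^m\times I.\]
The bonding map sends each such frame to the mean of its displayed dials, and then applies $W$. Choose $m$ so large that altering any one step of $L^{n+1}$ moves the image by less than $2^{-n}$ in $d_n$.
\end{enumerate}

By compactness of the parameter space, all depths and constants can be chosen independently of $\bs$. Then all the $X_\bs$ lie in one Hilbert cube, and $\{(\bs,x):x\in X_\bs\}$ is compact. Hence $\bs\mapsto X_\bs$ is a Borel map. We record three consequences of the construction.

\begin{itemize}
\item[(B)] For $k<n$, the frame $L^n$ arises from a refinement of $L^k$, of depth at least $n-k$, by substituting a frame (a \emph{block}) for each dial. The bonding map is the identity on the pieces of this refinement. Each dial is a function of its block and of the earlier steps of $L^n$, and is onto $I$ when those earlier steps are held fixed.
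\item[(T)] If $\pi_{n+1}(x)$ and $\pi_{n+1}(x')$ differ in at most $r\ge1$ steps, then $\dist(x,x')\le r2^{-n}$.
\item[(D)] Any $2n+4$ consecutive steps of $L^{n+1}$ include a copy of $N_0(s^i)$ for each $i\le n$.
\end{itemize}

By (B), a cut $c$ of $L^k$ determines a cut of every later $L^n$, which we also denote by $c$. The bonding maps send fibers at $c$ onto fibers at $c$.

\begin{lem}\label{lem:fiber}
Let $c$ be a cut of $L^k$, and let $C\subset X$ be a continuum on which $(\pi_k)_{<c}$ is not constant. Then $\pi_k(C)\supset L^k(\pi_k(x),c)$ for each $x\in C$. In particular, $\pi_k$ is ordered.
\end{lem}

\begin{proof}
Fix $z\in L^k(\pi_k(x),c)$. For large $n$, choose $z'\in L^n(\pi_n(x),c)$ above $z$, and regard the data $y_1,\dots,y_r$ from (1) as functions on $X$. If $y_{\ell-1}$ has diameter at least $\delta_n$ on some continuum, then by (2) the dial $p_\ell$ is onto $I$ there. So $y_\ell$ takes all possible values there, by Lemma \ref{lem:rule}(a), and by induction so do all later data.

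For large $n$ the cut $c$ comes right after some $y_\ell$, and one of $y_1,\dots,y_\ell$ has diameter greater than $\delta_n$ on $C$. Choose a subcontinuum of $C$ containing $x$ on which the largest diameter among $y_1,\dots,y_\ell$ is exactly $\delta_n$. It contains a point at which $y_{\ell+1}$ is the same as at $z'$. Through that point choose a further subcontinuum on which the largest diameter among $y_1,\dots,y_{\ell+1}$ is exactly $\delta_n$, and continue. We arrive at a point of $C$ whose data are within $\delta_n$ of those of $z'$. Its image in $L^k$ is within $2^{k-n}$ of $z$. Now let $n\to\infty$.
\end{proof}

\begin{lem}\label{lem:HI}
$X$ is hereditarily indecomposable and tree-like.
\end{lem}

\begin{proof}
Let $C,C'$ be non-degenerate subcontinua which meet. We may assume that, for infinitely many $n$, the first step of $L^{n+1}$ that varies on $C$ is no later than the first that varies on $C'$. By Lemma \ref{lem:fiber}, each point of $\pi_{n+1}(C')$ then differs in at most one step from a point of $\pi_{n+1}(C)$. So $C'\subset C$ by (T).

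By Lemma \ref{lem:fiber} again, $\pi_n$ is constant on every continuum on which the last dial of $L^n$ is constant. The monotone-light factorization of this dial therefore maps $X$, with fibers of diameter at most $2^{-n}$, onto a continuum that has a light map to $I$. Thus $X$ is a curve. Since frames are contractible, every map from $X$ to a graph is inessential, and $X$ is tree-like by the theorem of Case and Chamberlin \cite{CC}.
\end{proof}

Let $A$ be a non-degenerate subcontinuum of $X$. A \emph{level} of $A$ is a decomposition $\D$ of $A$ into subcontinua such that the element $\D(x)$ containing $x$ depends continuously on $x$. We allow $\{A\}$ and the decomposition into points. Write $\D>\E$ if $\D(x)\supsetneq\E(x)$ for all $x$. A function is \emph{$\D$-constant} if it is constant on each element of $\D$. Every subcontinuum of $A$ either lies in an element of $\D$ or is a union of elements.

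If $\E\ne\{A\}$, then $A/\E$ is a hereditarily indecomposable curve, because monotone maps preserve tree-likeness \cite{McL}. In a hereditarily indecomposable continuum with a Whitney map $\mu$, there is exactly one subcontinuum of each given size through each given point, and it depends continuously on both \cite{Kel}. Suppose $\D>\E$. Working in $A/\E$, and taking the subcontinua of size $(1-\eta)\mu(D)$ in each element $D$ of $\D$, we obtain levels $\D>\D'>\E$ with $\D'(x)$ uniformly as close to $\D(x)$ as we wish.

The \emph{class} of $x$ at a cut $c$ of $L^k$ is the inverse limit of the fibers $L^n(\pi_n(x),c)$, $n\ge k$. It is a continuum which projects onto these fibers, so it varies continuously with $x$. If $(\pi_k)_{<c}$ is not constant on $A$, the classes at $c$ of the points of $A$ form a level of $A$. A \emph{piece of $A$} is a coordinate $b=(\pi_k)_j|_A$, where $j$ is a piece of $L^k$ and $(\pi_k)_{<j}$ is not constant on $A$. Its \emph{upper} and \emph{lower classes} are the classes at the beginning and at the end of $j$.

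\begin{lem}\label{lem:upper}
Let $D$ be an upper class of a piece $b$ of $A$. Then $b$ is not full on any proper subcontinuum of $D$. If $f$ is an ordered map on $A$ and $f_j=b$ on $D$, then $f_{<j}$ is constant on $D$.
\end{lem}

\begin{proof}
For $x\in D$, let $D_m$ be the class of $x$ at the end of the first dial in the refinement of $b$ of depth $m$. These classes increase. By (B), the part of any $L^n$ corresponding to $b$ begins with a piece, and for large $m$ the cut defining $D_m$ lies in a very deep first subpiece of it. So $\pi_n(D_m)\to\pi_n(D)$, and $\bigcup D_m$ is dense in $D$. A proper subcontinuum of $D$ containing $x$ therefore lies in some $D_m$, on which a dial of $b$ is constant. Since $f$ is ordered, $f_{<j}$ is constant on each $D_m$, and hence on $D$.
\end{proof}

\section{Fillings}

In this section $A$ is a non-degenerate subcontinuum of $X_\bs$, and all frames are made of dials and pieces $N_d(s^i)$. We construct maps from $A$ to frames which locally just copy pieces of $A$.

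\begin{defn}
A map $f\colon A\to L$ is \emph{tame} if there is an $r$ with the following property. For each refinement of $L$, one can attach to each of its pieces $j$ finitely many disjoint open sets $O\subset A$, and to each such $O$ a piece $b_O$ of $A$, so that
\begin{itemize}
\item $O$ is a union of upper classes of $b_O$, and $f_j=b_O$ on $O$;
\item each point of $A$ lies in a set attached to $j$ for all but at most $r$ of the $j$.
\end{itemize}
If $\D>\E$, a \emph{filling of $L$ between $\D$ and $\E$} is a tame, ordered, $\E$-constant map $A\to L$ which is full on each element of $\D$.
\end{defn}

For example, a piece of $A$ is a filling between its upper and its lower classes. For any filling between $\D$ and $\E$, Lemma \ref{lem:upper} shows that the upper classes making up the attached sets lie in elements of $\D$.

Fillings can be concatenated. If $\D_0>\dots>\D_n$ and $c_\ell$ is a filling between $\D_{\ell-1}$ and $\D_\ell$, then $(c_1,\dots,c_n)$ is a filling of the product frame between $\D_0$ and $\D_n$. Indeed, a continuum on which one of $c_1,\dots,c_{\ell-1}$ varies contains an element of $\D_{\ell-1}$.

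\begin{lem}\label{lem:piece}
Each piece $N_d(s^i)$ has a filling between any two levels $\D>\E$.
\end{lem}

\begin{proof}
Fix a Whitney map $\mu$ and a large $n$. Given $D\in\D$, consider the first step of $L^{n+1}$ that varies on $D$. The diameters of elements of $\D$ are bounded below, so by (T) this step is followed by at least $2n+4$ others. By (D), the next $2n+4$ steps include a copy of $N_0(s^i)$. By Lemma \ref{lem:fiber} and (T), the lower class $Q(x)$ of this copy is within $(2n+5)2^{-n}$ of $D$ for each $x\in D$. Hence, if $n$ is large enough (independently of $D$), the copy has these two properties:
\begin{itemize}
\item the part of $\pi_{n+1}$ before it is not constant on $D$;
\item $\mu(Q(x))>\mu(\E(x))$, and so $Q(x)\supset\E(x)$, for all $x\in D$.
\end{itemize}
Both are open conditions on $D$.

List the copies of $N_0(s^i)$ among the steps of $L^{n+1}$ in order, and let $b_k$ be a piece of depth $d$ in the $k$-th copy. Take a partition of unity $(w_k)$ on $A/\D$ such that the $k$-th copy has both properties wherever $w_k>0$. Let $b(x)$ be the mixture of the points $b_k(x)$ with times $t_k=w_1+\dots+w_k$. Then $b$ is $\E$-constant. It is full on each $D\in\D$, because by Lemma \ref{lem:fiber} the $b_k$ in use take arbitrary values on $D$ simultaneously.

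Suppose that $j$ is a dial and that $b_{<j}$ varies on a continuum $C\subset D$. Then $(b_k)_{<j}$ varies on $C$ for some $k$ such that $t_{k-1}$ is earlier than the beginning of $j$. Every $b_{k'}$ contributing to $b_j$ has $k'\ge k$. By Lemma \ref{lem:fiber}, the dials $(b_{k'})_j$ are all $0$ at one point of $C$ and all $1$ at another. So $b$ is ordered.

Finally, a piece $j$ of $N_d(s^i)$ is copied from $b_k$ on the open set where its closed time interval lies in $(t_{k-1},t_k)$. This set is a union of elements of $\D$, and hence of upper classes. At any point, only boundedly many pieces of a refinement have a $t_k$ in their time interval. So $b$ is tame.
\end{proof}

For dials we need the following result.

\begin{thm}[Hoehn and Oversteegen {\cite{HO}}]\label{thm:HO}
Let $k$ be a map from a hereditarily indecomposable continuum $Y$ to a graph $G$. If an open set $U\subset G\times(0,1)$ separates $G\times\{0\}$ from $G\times\{1\}$ in $G\times I$, then there is a map $t\colon Y\to I$ with $(k(y),t(y))\in U$ for all $y$.
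\end{thm}

\begin{cor}\label{cor:ivt}
Let $Y$ be a hereditarily indecomposable curve and $\delta>0$. If a map $H\colon Y\times I\to\R$ satisfies $H(y,0)<\delta$ and $H(y,1)>-\delta$ for all $y$, then there is a map $t\colon Y\to I$ with $|H(y,t(y))|<\delta$ for all $y$.
\end{cor}

\begin{proof}
Extend $H$ to $Y\times[-1,2]$ with a large positive slope on both added intervals, so that $H(\cdot,-1)<-\delta$ and $H(\cdot,2)>\delta$. A fine partition of unity of order two gives a map $k$ from $Y$ to a graph $G$, and a function $H'$ on $G\times[-1,2]$ which satisfies the same two inequalities, such that $|H'(k(y),t)-H(y,t)|<\delta/2$. Applying Theorem \ref{thm:HO} to $\{|H'|<\delta/2\}$ gives a solution $t\colon Y\to[-1,2]$. Where $t(y)<0$ we have $-\delta<H(y,t(y))\le H(y,0)<\delta$, and similarly where $t(y)>1$. So we may truncate $t$ to $I$.
\end{proof}

\begin{lem}\label{lem:dial}
Let $\D>\E$, and let $p\colon A\to\R$ be an $\E$-constant map. Let $J(x,u)$ be compact intervals (possibly points), continuous in $(x,u)\in A\times I$ and $\D$-constant in $x$. Suppose that
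\[d_H\Bigl(\bigcup_uJ(x,u),\ p(\D(x))\Bigr)<\delta\quad\text{for all }x.\]
Then there are a level $\D>\D'>\E$ and a filling $u\colon A\to I$ between $\D$ and $\D'$ such that $d_H\bigl(J(x,u(x)),p(\D'(x))\bigr)<\delta$ for all $x$.
\end{lem}

\begin{proof}
We work in the hereditarily indecomposable curve $Y=A/\E$. Choose $\eta>0$ so that the hypothesis holds with $\delta-4\eta$. For $v\in I$, let $z(x,v)$ be the point of $J(x,v)$ at relative position $\saw(Mv)$. Take $M>3$ so large that
\begin{equation}\label{eq:zig}
d_H\bigl(z(x,V),J(x,u)\bigr)\le\eta
\end{equation}
whenever $V\subset I$ is an interval of length between $2/M$ and $3/M$ and $u\in V$. Then $d_H(z(x,I),p(\D(x)))\le\delta-3\eta$. Extend $z$ to all real $v$ by $z(x,v)=z(x,\saw v)$.

We first find a map $v\colon Y\to I$, onto $I$ on each element of $\D$, with
\begin{equation}\label{eq:solve}
|z(x,v(x))-p(x)|<\delta-2\eta .
\end{equation}
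Choose a level $\D''<\D$ of $Y$ with $d_H(p(\D''(x)),p(\D(x)))<\eta$. The curve $Y/\D''$ has a light map to $\R$ (see \cite[\S45]{Kur}). A large multiple of it is a $\D''$-constant map $\chi$ which varies by at least $6$ on each element of $\D$.

The closed set $P=\{x:p(x)\le\max p(\D(x))-\eta\}$ contains no element of $\D''$, so each of its components lies in such an element. On a component, then, $\chi$ and $z(x,\cdot)$ do not depend on $x$, and $z(x,\cdot)$ attains its minimum within distance $1$ of $\chi$. By compactness there is a locally constant $\alpha\colon P\to\R$ with $|\alpha-\chi|\le2$ and
\[z(x,\alpha(x))<p(x)+\delta-2\eta .\]
Extend $\alpha$ to $Y$, keeping $|\alpha-\chi|\le2$. Off $P$ the displayed inequality holds whatever $\alpha(x)$ is. Symmetrically, there is a map $\beta\colon Y\to\R$ with $|\beta-\chi|\le2$ and $z(x,\beta(x))>p(x)-\delta+2\eta$. Corollary \ref{cor:ivt} gives a solution $(1-t)\alpha+t\beta$ of \eqref{eq:solve}. It stays within $2$ of $\chi$, so it varies by at least $2$ on each element of $\D$. Its composition with $\saw$ is the desired $v$.

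Let $\mu\le1$ be a Whitney map for $Y$. Then $C\mapsto\diam v(C)+\mu(C)/M$ is also a Whitney map; let $\D'$ consist of the continua on which it equals $3/M$. For $C\in\D'$ the interval $v(C)$ has length between $2/M$ and $3/M$. On $C$ put
\[u=\frac{\min v(C)}{1-\diam v(C)}\in v(C).\]
Then $u$ takes the values $0$ and $1$ on each element of $\D$, and \eqref{eq:zig} and \eqref{eq:solve} give the conclusion.
\end{proof}

\begin{lem}\label{lem:solve}
Let $\D>\E$, let $p\colon A\to\R$ be an $\E$-constant map, and let $L$ be a frame. Let $\Phi\colon A\times L\to\R$ be a map, $\D$-constant in the first variable, with $d_H(\Phi(x,L),p(\D(x)))<\delta$ for all $x$. Then $L$ has a filling $c$ between $\D$ and $\E$ with $|\Phi(x,c(x))-p(x)|<\delta$ for all $x$. In particular, every frame has a filling between $\D$ and $\E$.
\end{lem}

\begin{proof}
By the Stone--Weierstrass theorem we may assume, after decreasing $\delta$ slightly, that $\Phi(x,z)$ depends on $z$ only through its data in some refinement. Split each piece of that refinement once more, and regard the resulting factors as the steps $L_1,\dots,L_T$ of $L$. If $L_\ell$ is a piece, then
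\begin{equation}\label{eq:flat}
\Phi(x,L(z,\ell))=\Phi(x,L(z,\ell-1)).
\end{equation}
This is because $\Phi$ sees $L_\ell$ only through the value of the piece from which it was split, and the last dial of that piece can still produce any value.

We construct levels $\D=\D_0>\D_1>\dots>\D_T>\E$ and fillings $c_\ell$ of $L_\ell$ between $\D_{\ell-1}$ and $\D_\ell$. Writing $J_\ell(x)$ for the image under $\Phi(x,\cdot)$ of the fiber over $(c_1(x),\dots,c_\ell(x))$, we maintain the inequality
\[d_H\bigl(J_\ell(x),p(\D_\ell(x))\bigr)<\delta .\]
If $L_\ell$ is a dial, apply Lemma \ref{lem:dial} to the images of the fibers over the points $(c_1(x),\dots,c_{\ell-1}(x),u)$. If $L_\ell$ is a piece, then $J_\ell=J_{\ell-1}$ by \eqref{eq:flat}; take $\D_\ell$ close enough to $\D_{\ell-1}$ and apply Lemma \ref{lem:piece}. Put $c=(c_1,\dots,c_T)$. Since $J_T(x)=\{\Phi(x,c(x))\}$, we are done.
\end{proof}

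Our last tool lets us switch from one filling to another at a variable time. Let $L$ have $T$ steps. Call a map $\tau\colon L\to[0,T]$ \emph{predictable} if, for each $\ell=1,\dots,T$, the function $\min\{\tau,\ell\}$ depends only on the first $\ell-1$ coordinates.

\begin{lem}\label{lem:splice}
Let $g$ be a filling of $L$ between $\{A\}$ and $\D$, and let $\D>\E$. For finitely many indices $k$, let $\alpha_k<T$ be a non-negative integer, let $\tau_k\ge\alpha_k$ be predictable, and let $c_k$ be a filling of $L_{>\alpha_k}$ between $\D$ and $\E$. Suppose the sets $\{\tau_k<T\}$ are disjoint. Put
\[h(x)=\bigl[g(x),\ (g(x)_{<\alpha_k},c_k(x))\bigr]_{\tau_k(g(x))}\quad\text{if }\tau_k(g(x))<T,\]
and $h(x)=g(x)$ if there is no such $k$. Then $h$ is a filling between $\{A\}$ and $\E$.
\end{lem}

\begin{proof}
The map $h$ is continuous and $\E$-constant, and $t=\min_k\tau_k\circ g$ is $\D$-constant. Let $j$ be a dial, beginning at time $a$, and let $C$ be a subcontinuum. If $C$ lies in an element of $\D$ and $h_{<j}$ varies on $C$, then $t<a$ and the relevant $(c_k)_{<j}$ varies on $C$. So $h_j=(c_k)_j$ maps $C$ onto $I$.

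Now let $C$ be a union of elements of $\D$. If $t\le a$ on one of them, $h_j$ maps it onto $I$. Otherwise $h_{<j}=g_{<j}$ on $C$. If this varies, or if $C=A$, then $C$ contains an element of $\D$ on which $g_j=0$. There $h_j$ is either $0$ or a constant multiple of some $(c_k)_j$, so it takes the value $0$. Likewise $h_j$ takes the value $1$ on $C$. Thus $h$ is ordered and full on $A$.

For tameness we may ignore the finitely many pieces which are steps of $L$. Any other piece $j$ has a time interval $[a,a']$ with $\ell-1\le a<a'<\ell$ for some $\ell$. Intersect the sets attached to $j$ for $g$ with $\{t>a'\}$. By predictability, this last set is defined in terms of $g_{<j}$, so by Lemma \ref{lem:upper} the intersections are still unions of upper classes. Intersect the sets attached to $j$ for $c_k$ with $\{\tau_k\circ g<a\}$, which is a union of elements of $\D$. Together these disjoint sets serve for $h$. At a point $x$, the only new exceptions are the pieces whose time interval contains $t(x)$, and each refinement has at most two of those.
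\end{proof}

\section{Homeomorphisms}

\begin{thm}\label{thm:homeo}
Suppose that $\{s^i+c_0:i\in\N\}=\{t^i+c_0:i\in\N\}$. Then every non-degenerate subcontinuum $A$ of $X_\bs$ is homeomorphic to every non-degenerate subcontinuum $B$ of $X_\bt$. In particular, $X_\bs$ is hereditarily equivalent.
\end{thm}

Fix such $A$ and $B$. By Lemma \ref{lem:convert}, the frames of $X_\bs$ and $X_\bt$ are made of the same pieces, so the results of the previous section apply to both continua and all these frames.

For large $n$, let $K$ be the product of those steps of $L^n$ which come after the first one that varies on $A$. We call the projection $q\colon A\to K$ the $n$-th \emph{tail} of $A$. By Lemma \ref{lem:fiber} it is onto, even when the omitted steps are fixed at their values at a point of $A$. Each cut of $K$ gives a level of $A$ whose elements map onto the fibers at that cut. By (T), points whose tails differ in at most one step are within $2^{2-n}$ of each other. A \emph{chart} on $A$ or $B$ is a filling between the one-element level and the decomposition into points.

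\begin{lem}\label{lem:invert}
Let $q\colon A\to K$ be a tail, $f\colon B\to K$ a chart, and $\e>0$. For each sufficiently late tail $q'\colon B\to L$ there is a chart $g\colon A\to L$ such that
\[q'(y)=g(x)\quad\Longrightarrow\quad\dist(f(y),q(x))<\e .\]
\end{lem}

\begin{proof}
Let $r$ witness the tameness of $f$. Refine $K$ so far that altering $r$ pieces moves a point by less than $\e/2$, and call the resulting steps $K_1,\dots,K_m$. Each piece among them is followed by a dial. Choose $0<\theta<1/20$ so that moving every coordinate by less than $(13+m)\theta$ moves a point by less than $\e/2$.

Suppose $K_i$ is a piece, and consider the sets $O$ attached to it. Choose a map $\lambda_i\colon B\to I$, constant on the upper classes in each $O$, which vanishes outside a union of compact sets $E_O\subset O$, each a union of upper classes. By compactness, we can arrange that at each point of $B$ all but at most $r$ of the $\lambda_i$ equal $1$. If $K_i$ is a dial, put $\lambda_i=1$. Define
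\[\Delta_i(x,y)=\lambda_i(y)\dist(f_i(y),q_i(x)).\]
It suffices to find a chart $g$ such that $\Delta_i(x,y)<(13+m)\theta$ for all $i$ whenever $q'(y)=g(x)$.

Note that $\Delta_i(x,\cdot)$ is constant on every continuum $Q$ on which $f_i$ is constant. Indeed, if $Q$ meets an upper class in some $O$, it cannot contain that class, so it lies inside it.

Take the tail $q'\colon B\to L=L_1\times\dots\times L_T$ so late that the following hold.
\begin{enumerate}
\item[(i)] If $q'(y)$ and $q'(y')$ differ in at most one step, then each of the functions $f_i$, $b_O$ and $\Delta_i(x,\cdot)$ differs by less than $\theta$ at $y$ and $y'$.
\item[(ii)] The sets $q'(E_O)$ and $q'(B\setminus O)$ are disjoint for each $O$.
\item[(iii)] Each $b_O$ corresponds, as in (B), to a run of consecutive steps of $L$, occupying a time interval $[\alpha_O,\beta_O]$.
\end{enumerate}

Let $\E_0>\dots>\E_m$ be the levels of $A$ given by the beginning of $K_1$ and the ends of $K_1,\dots,K_m$. If $i=0$ or $K_i$ is a dial, put $\D_i=\E_i$. If $K_i$ is a piece, choose $\E_i>\D_i>\E_{i+1}$ with $d_H(q_{i+1}(D),I)<\theta$ for all $D\in\D_i$. We construct fillings $g_i$ of $L$ between $\{A\}$ and $\D_i$ such that
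\begin{equation}\label{eq:ind}
\Delta_j(x,y)<(13+i)\theta\quad\text{whenever }j\le i\text{ and }q'(y)=g_i(x).
\end{equation}
Then $g=g_m$ will be as required. Lemma \ref{lem:solve} supplies $g_0$. In passing from $g_{i-1}$ to $g_i$ we shall ensure the following.
\begin{itemize}
\item[($*$)] If $q'(y)=g_{i-1}(x)$, there is a continuum $Q\ni y$ on which $f_1,\dots,f_{i-1}$ are constant and such that $g_i(x)\in q'(Q)$.
\end{itemize}
By (i) and the note above, ($*$) gives \eqref{eq:ind} for $j<i$. So besides ($*$) we need only estimate $\Delta_i$.

\smallskip
\emph{Case 1: $K_i$ is a dial.} By (i) and a partition of unity, there is a map $\varphi\colon L\to I$ with $|\varphi\circ q'-f_i|<\theta$. Altering one step changes $\varphi$ by less than $3\theta$. Let $\omega_\ell(z)$ be the length of the interval $\varphi(L(z,\ell))$, for $\ell=0,\dots,T$. Then $\omega_0>1-2\theta$, $\omega_T=0$, and $\omega_{\ell-1}-\omega_\ell<6\theta$. The function
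\[\tau(z)=\min_\ell\Bigl(\ell+\frac T\theta\max\{0,\ \omega_\ell(z)-1+5\theta\}\Bigr)\]
is predictable. There are integers $\ell\le\tau(z)\le\ell'$ with
\[\omega_\ell(z)\le1-4\theta\quad\text{and}\quad\omega_{\ell'}(z)>1-11\theta.\]
Namely, let $\ell$ attain the minimum, and let $\ell'$ be the first index with $\omega_{\ell'}(z)\le1-5\theta$. The set of mixtures $[z,z']_{\tau(z)}$, $z'\in L$, contains $L(z,\ell')$ and is contained in $L(z,\ell)$.

For $x\in A$ write $z=g_{i-1}(x)$, and put $\Phi(x,z')=\varphi([z,z']_{\tau(z)})$. Then $\Phi(x,L)$ is within $12\theta$ of $q_i(\D_{i-1}(x))$. Lemma \ref{lem:solve} gives a filling $c$ of $L$ between $\D_{i-1}$ and $\D_i$ with $|\Phi(x,c(x))-q_i(x)|<12\theta$. By Lemma \ref{lem:splice}, $g_i(x)=[z,c(x)]_{\tau(z)}$ is a filling between $\{A\}$ and $\D_i$, and $\Delta_i(x,y)<13\theta$ when $q'(y)=g_i(x)$.

For ($*$), let $Q$ be the class of $y$ at the cut $\ell$. Then $f_i(Q)$ has length at most $1-2\theta$. Since $f$ is ordered, $f_1,\dots,f_{i-1}$ are constant on $Q$.

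\smallskip
\emph{Case 2: $K_i$ is a piece.} Here $\D_{i-1}=\E_{i-1}$. Let $O$ be attached to $K_i$. Fix the steps omitted from the tail $L$ at their values at some point of $B$. The bonding map of $X_\bt$ then gives a map $\Theta_O\colon L_{<\beta_O}\to K_i$, and by (i)
\[\dist\bigl(\Theta_O(q'(y)_{<\beta_O}),\,b_O(y)\bigr)<\theta\quad\text{for all }y\in B.\]

By (B), the steps of $L$ in $[\alpha_O,\beta_O]$ arise from a refinement of $K_i$ by substituting blocks for dials. We go through the steps of this refinement in order. For each, we fill the corresponding part of $L$ between the levels of $A$ at the two ends of that step. For a piece, we use the corresponding coordinate of $q$. For a dial, we fill its block by Lemma \ref{lem:solve} with a very small $\delta$. There $p$ is the corresponding coordinate of $q$, and $\Phi$ is the corresponding coordinate of $\Theta_O$, with $g_{i-1}(x)_{<\alpha_O}$ and the fillings already chosen substituted for the earlier steps. Both $p$ and $\Phi$ are onto $I$, as that lemma requires. Last, we fill $L_{>\beta_O}$ in any way between $\E_i$ and $\D_i$. The result is a filling $c_O$ of $L_{>\alpha_O}$ between $\D_{i-1}$ and $\D_i$ with
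\[\dist\bigl(\Theta_O\bigl((g_{i-1}(x)_{<\alpha_O},c_O(x))_{<\beta_O}\bigr),\,q_i(x)\bigr)<\theta .\]

The two compact sets in (ii) are unions of fibers at $\alpha_O$. Choose a map $\tau_O\colon L\to[\alpha_O,T]$, depending only on $z_{<\alpha_O}$, which equals $\alpha_O$ on $q'(E_O)$ and $T$ on $q'(B\setminus O)$. It is predictable. The preimage under $q'$ of $\{\tau_O<T\}$ lies in $O$, so these sets are disjoint. Let $g_i$ be the filling obtained from $g_{i-1}$, the $\tau_O$ and the $c_O$ by Lemma \ref{lem:splice}.

To check ($*$), let $q'(y)=g_{i-1}(x)$. If $\tau_O(g_{i-1}(x))<T$ for some $O$, then $y\in O$, and by Lemma \ref{lem:upper} we may take for $Q$ the upper class of $b_O$ containing $y$. Otherwise take $Q=\{y\}$.

Finally, suppose $q'(y)=g_i(x)$ and $\lambda_i(y)>0$, so that $y\in E_O$ for some $O$. Passing from $g_{i-1}(x)$ to $g_i(x)$ changes none of the numbers $\tau_{O'}$: the at most one which is less than $T$ depends only on unchanged coordinates, and the others stay equal to $T$ by disjointness. So $\tau_O(g_{i-1}(x))=\alpha_O$ and $g_i(x)=(g_{i-1}(x)_{<\alpha_O},c_O(x))$. As $f_i(y)=b_O(y)$, the two estimates for $\Theta_O$ give $\Delta_i(x,y)<2\theta$.
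\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:homeo}]
Take a tail $q\colon A\to K$, a chart $f\colon B\to K$ (Lemma \ref{lem:solve}), and $\e>0$. Put
\[R_0=\{(x,y)\in A\times B:\dist(q(x),f(y))\le\e\}.\]
Let $q'$ and $g$ be given by Lemma \ref{lem:invert}. By compactness, for all small $\e'>0$ the set
\[R_1=\{(x,y)\in A\times B:\dist(q'(y),g(x))\le\e'\}\]
is contained in $R_0$. It projects onto $A$, since $q'$ is onto. Its sections $\{y:(x,y)\in R_1\}$ are as small as we wish, if $q'$ is late enough and $\e'$ is small enough.

Now exchange the roles of $A$ and $B$, and repeat. We obtain compact sets $R_0\supset R_1\supset\cdots$. The odd ones project onto $A$, with sections over points of $A$ shrinking uniformly to diameter zero, and the even ones do the same over $B$. Their intersection is a compact set which is the graph of a bijection $A\to B$. This bijection is a homeomorphism.
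\end{proof}

\section{Proof of main results}

For $s\in I^\N$, write $X_s$ for the continuum attached to the constant sequence $(s,s,\dots)$. By Lemma \ref{lem:fiber}, $X_\bs$ has an ordered map onto each $N_0(s^i)$. Composing with a surjection, we see that
\begin{equation}\label{eq:onto}
\text{if a continuum $Y$ maps onto $X_\bs$, then $s^i\in\Sigma(Y)$ for every $i$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:many}]
Each $X_s$ is hereditarily equivalent by Theorem \ref{thm:homeo}, and embeds in $\R^3$ because it is a curve. By \eqref{eq:onto} and Corollary \ref{cor:small}, any one continuum maps onto $X_s$ for only countably many $s\in\{0,1\}^\N$.

The set of pairs $(s,t)$ of binary sequences for which $X_s$ maps onto $X_t$ is analytic, since $s\mapsto X_s$ is Borel. Its vertical sections are countable, so it is meager by the Kuratowski--Ulam theorem. By Mycielski's theorem \cite[19.1]{Kec}, there is a Cantor set $C\subset\{0,1\}^\N$ such that no two distinct points of $C$ form such a pair. The continua $X_s$, $s\in C$, are as required.
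\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) The translation action of $c_0$ on $\R^\N$ is turbulent. By Hjorth's theorem \cite[Chapter 3]{Hjo}, any Borel map from $\R^\N$ to countable structures which sends $c_0$-equivalent points to isomorphic structures must therefore send a comeager set into one isomorphism class.

For $a\in\R^\N$ put $s(a)=(\saw a_k)_{k\in\N}$. If $a-a'\in c_0$, then $X_{s(a)}$ and $X_{s(a')}$ are homeomorphic, by Theorem \ref{thm:homeo}. So an assignment as in (1) would make $X_{s(a)}$ homeomorphic to one continuum $Y$ for comeagerly many $a$. By \eqref{eq:onto}, all these $a$ would satisfy $s(a)\in\Sigma(Y)$. But by Corollary \ref{cor:small}, the set of such $a$ is covered by countably many products of proper closed subsets of $\R$, and so it is meager. This is a contradiction.

(2) Let $E$ be the relation on $(\{0,1\}^\N)^\N$ which holds between $\bs$ and $\bt$ when $X_\bs$ and $X_\bt$ are homeomorphic. It is an analytic equivalence relation. By Theorem \ref{thm:homeo}, it contains the relation $=^+$ of enumerating the same set. A theorem of Kanovei, Sabok and Zapletal \cite[Theorem 6.24]{KSZ} states that for any such $E$, either $E$ has a comeager class or $=^+$ is Borel reducible to $E$. By \eqref{eq:onto} and Corollary \ref{cor:small}, the term $s^0$ takes only countably many values on each $E$-class, so every class is meager. Hence there is a Borel reduction of $=^+$ to $E$, and we compose it with $\bs\mapsto X_\bs$.
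\end{proof}

\begin{thebibliography}{KSZ13}

\bibitem[Bin51]{Bing} R.~H. Bing, \emph{Concerning hereditarily indecomposable continua}, Pacific J. Math. \textbf{1} (1951), 43--51.

\bibitem[BJ59]{BJ} R.~H. Bing and F.~B. Jones, \emph{Another homogeneous plane continuum}, Trans. Amer. Math. Soc. \textbf{90} (1959), 171--192.

\bibitem[CC60]{CC} J.~H. Case and R.~E. Chamberlin, \emph{Characterizations of tree-like continua}, Pacific J. Math. \textbf{10} (1960), 73--84.

\bibitem[Coo70]{Cook} H.~Cook, \emph{Tree-likeness of hereditarily equivalent continua}, Fund. Math. \textbf{68} (1970), 203--205.

\bibitem[Hen60]{Hen} G.~W. Henderson, \emph{Proof that every compact decomposable continuum which is topologically equivalent to each of its nondegenerate subcontinua is an arc}, Ann. of Math. (2) \textbf{72} (1960), 421--428.

\bibitem[Hjo00]{Hjo} G.~Hjorth, \emph{Classification and orbit equivalence relations}, Mathematical Surveys and Monographs, vol.~75, Amer. Math. Soc., 2000.

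\bibitem[HO18]{HO} L.~C. Hoehn and L.~G. Oversteegen, \emph{A complete classification of hereditarily equivalent plane continua}, arXiv:1812.08846.

\bibitem[KSZ13]{KSZ} V.~Kanovei, M.~Sabok, and J.~Zapletal, \emph{Canonical Ramsey theory on Polish spaces}, Cambridge Tracts in Mathematics, vol.~202, Cambridge Univ. Press, 2013.

\bibitem[Kec95]{Kec} A.~S. Kechris, \emph{Classical descriptive set theory}, Graduate Texts in Mathematics, vol.~156, Springer, 1995.

\bibitem[Kel42]{Kel} J.~L. Kelley, \emph{Hyperspaces of a continuum}, Trans. Amer. Math. Soc. \textbf{52} (1942), 22--36.

\bibitem[Kur68]{Kur} K.~Kuratowski, \emph{Topology. Vol. II}, Academic Press, 1968.

\bibitem[Lew85]{Lew} W.~Lewis, \emph{Continuous curves of pseudo-arcs}, Houston J. Math. \textbf{11} (1985), 91--99.

\bibitem[Maz21]{Maz} S.~Mazurkiewicz, \emph{Probl\`eme 14}, Fund. Math. \textbf{2} (1921), 286.

\bibitem[McL72]{McL} T.~B. McLean, \emph{Confluent images of tree-like curves are tree-like}, Duke Math. J. \textbf{39} (1972), 465--473.

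\bibitem[Mio63]{Mio} J.~Mioduszewski, \emph{Mappings of inverse limits}, Colloq. Math. \textbf{10} (1963), 39--44.

\bibitem[Moi48]{Moi} E.~E. Moise, \emph{An indecomposable plane continuum which is homeomorphic to each of its nondegenerate subcontinua}, Trans. Amer. Math. Soc. \textbf{63} (1948), 581--594.

\bibitem[TV98]{TV} B.~S. Tsirelson and A.~M. Vershik, \emph{Examples of nonlinear continuous tensor products of measure spaces and non-Fock factorizations}, Rev. Math. Phys. \textbf{10} (1998), 81--145.

\bibitem[War32]{War} Z.~Waraszkiewicz, \emph{Une famille ind\'enombrable de continus plans dont aucun n'est l'image continue d'un autre}, Fund. Math. \textbf{18} (1932), 118--137.

\end{thebibliography}

\end{document}
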